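\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\Cx}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cS}{\mathscr S}
\newcommand{\cK}{\mathscr K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}

\title[Periodically driven anharmonic oscillators]
{Absolutely continuous Floquet spectrum and exponential energy growth
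for periodically driven anharmonic oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Schr\"odinger operators with confining superquadratic polynomial
potentials, smooth and periodic in time, whose Floquet operators have absolutely
continuous spectrum. In dimension at least six a quartic potential suffices, and the
anisotropic Shubin--Sobolev norms grow exponentially for an open dense set of data.
In dimension at least eight the time dependence can be restricted to arbitrarily
small terms of lower degree, and the growth is then a power of time.
Both constructions work for every period.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We study the long time behavior of solutions to the Cauchy problem
\begin{equation}\label{eq:cauchy}
\left\{
\begin{array}{rl}
\partial_t u(t,x) + i H(t) u(t,x) & = 0, \quad x \in \R^d, \quad t \in \R, \\
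u(0,\cdot) & = u_0,
\end{array}
\right.
\end{equation}
where $H(t) = -\Delta + V(t,x)$. The potential is a real polynomial in $x$ of degree
$2k \geqs 4$ with positive definite leading part, and its coefficients are smooth
$T$-periodic functions of $t$. The propagator over one period is the Floquet
operator $\cK$.

The stability problem for periodically driven quantum systems goes back to
\cite{Bellissard,Enss,Howland}. It asks whether the drive can carry a confined
particle to infinite energy, and in spectral terms whether $\cK$ can have continuous
spectrum. For the harmonic oscillator this happens at resonant periods.
The frequencies of an anharmonic oscillator increase with the energy, so a smooth
drive looks ever slower to the particle, and the known theorems point towards
stability. To our knowledge it has been open whether any equation of the form
\eqref{eq:cauchy}, in any dimension, has absolutely continuous Floquet spectrum.
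We show that such equations exist.

We measure growth in the anisotropic Shubin--Sobolev norms
$\| u \|_s = \| (1 - \Delta + |x|^{2k})^{\frac{s}{2k}} u \|_{L^2}$.
They can grow at most exponentially. In the main result, Theorem \ref{thm:main1},
we take any $d \geqs 6$, $k \geqs 2$ and $T > 0$, and we give a homogeneous potential
for which $\cK$ contains a bilateral shift of infinite multiplicity.
There are Schwartz solutions such that
\begin{equation}\label{eq:exprate}
\| u(t) \|_s \asymp e^{\gamma s t}, \quad t \geqs 0, \quad s \geqs 0,
\qquad \gamma = \frac{3 \log (1+\sqrt 2)}{(k+1) T},
\end{equation}
and the lower bound holds for an open dense set of data.

Exponential growth requires the leading part of $V$ to depend on time.
Our second result, Theorem \ref{thm:main2}, concerns the perturbative case
\begin{equation*}
V(t,x) = V_0(x) + \alpha W(t,x),
\end{equation*}
with $V_0$ homogeneous of degree $2k$ and $W$ of degree $2k-2$.
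For $d \geqs 8$ and $k \geqs 8$ we find $V_0$ and $W$ such that $\cK$ contains a
bilateral shift, and some Schwartz solution satisfies
\begin{equation}\label{eq:powerrate}
\| u(t) \|_s \asymp (1+t)^{\frac{s}{k+1}}, \quad t \geqs 0, \quad s \geqs 0.
\end{equation}
This holds for every $\alpha > 0$ and every period.

We work in the anisotropic setting of Cappiello, Rodino and Wahlberg \cite{CRW1}.
They single out the Hamiltonians $a$ that satisfy
\begin{equation}\label{eq:critical}
a(R x, R^\sigma \xi) = R^{1+\sigma} a(x,\xi), \quad R > 0.
\end{equation}
The flow of such a Hamiltonian commutes with the anisotropic scaling, and they prove
that it transports anisotropic Gabor singularities
\cite[Proposition~6.2 and Theorem~8.3]{CRW1}. For us the point is that such a flow
acts in the same way, and at the same speed, at all energies.
In \eqref{eq:cauchy} we have $\sigma = k$, and $H(t)$ has order $2k > 1 + \sigma$,
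so their theorem does not apply (cf.\ \cite{CRW2}). We use the excess order to pin the
solution to a scale invariant family of two-dimensional tori. The tori are moved by a
flow whose Hamiltonian satisfies \eqref{eq:critical}, and we show that the solution
follows this flow to infinite order in the energy. After one period the family of tori
is back in place, but a hyperbolic automorphism has acted on it. This multiplies the
angular momenta, and by scale invariance the process repeats.

In dimension one the gaps between eigenvalues increase. This excludes absolutely
continuous Floquet spectrum for bounded perturbations that are smooth in time, by
work of Howland \cite{Howland}, extended in \cite{Joye,Nenciu1}. For small
perturbations and most frequencies the equation is reducible and the spectrum is
pure point \cite{Bambusi,BambusiGraffi}. For perturbations of lower order the Sobolev
norms grow more slowly than any power of $t$ \cite{BGMR}. Bambusi and Langella
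\cite{BL} extended the last result to steep integrable systems, which include the
radial anharmonic oscillator in the plane. For general potentials there are the
polynomial and exponential upper bounds of Maspero and Robert \cite{MR}.
By Theorem \ref{thm:main2}, neither reducibility nor subpolynomial growth extends to
all homogeneous polynomial oscillators.

For the harmonic oscillator, instability is proved for instance in
\cite{Delort,GraffiYajima,LMR}. For anharmonic oscillators Haus and Maspero \cite{HM}
obtain growth on long finite time intervals in a semiclassical regime.
The work closest to ours is that of Turaev \cite{Turaev}, see also \cite{DJT}.
He observed that a slow cycle which creates and destroys a quantum number permutes
the eigenstates in the adiabatic limit, and that the iterates of the permutation can
raise the energy exponentially. We owe to him the idea of changing the conserved
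quantities during the cycle. Here the period is fixed and the exact evolution is
controlled for all times. A Floquet operator that permutes Fourier modes by a
hyperbolic matrix occurs in Weigert's model \cite{Weigert} of a charged particle on a
torus. Our tools are versions of the adiabatic expansion \cite{Nenciu2}, the harmonic
approximation \cite{Simon} and Cook's method, which we prove in the form needed.

The paper is arranged as follows. Section \ref{sec:prelim} fixes notation and gives
a priori bounds. Section \ref{sec:adiabatic} contains an adiabatic theorem in which the
large parameter is the energy. It is applied to moving tori in Section \ref{sec:tori}
and to forcing of lower degree in Section \ref{sec:lower}. The main results are stated
and proved in Section \ref{sec:main}, and Section \ref{sec:examples} gives examples
and lists the cases left open.

\section{Preliminaries}\label{sec:prelim}

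The norm and inner product of $L^2$ are $\| \cdot \|$ and $(\cdot,\cdot)$.
The notation $f \lesssim g$ means $f \leqs C g$, and $f \asymp g$ means
$f \lesssim g \lesssim f$. Constants may depend on $k$, $T$, the potential and the
indices of norms, but not on $t$ or on the large parameter $R$ used below.
For unit vectors that depend on $R$ we write $f \simeq g$ if
\begin{equation*}
\min_{|c| = 1} \| f - c g \| = O(R^{-L}) \quad \text{for every } L \geqs 0.
\end{equation*}

Fix an integer $k \geqs 2$. For $s \geqs 0$ let $M_s$ be the domain of
$(1 - \Delta + |x|^{2k})^{s/2k}$, with the norm $\| \cdot \|_s$.
This is the space $M_{\sigma,s}$ of \cite{CRW1} with $\sigma = k$.
The intersection of these spaces is the Schwartz space $\cS$, and
\begin{equation}\label{eq:interpolation}
\| u \|_{\theta s} \leqs \| u \|_s^{\theta} \| u \|^{1-\theta},
\quad 0 \leqs \theta \leqs 1.
\end{equation}

\begin{defn}
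A potential $V(t,x)$ is \emph{admissible} if it is a real polynomial in $x$ of degree
$2k$, with smooth $T$-periodic coefficients, whose homogeneous part of degree $2k$ is
positive for $x \neq 0$.
\end{defn}

For such $V$ the symbol $|\xi|^2 + V$ is elliptic of order $2k$ in the anisotropic
Shubin calculus, uniformly in $t$. In this calculus elliptic operators have
parametrices, and operators of order $m$ map $M_{s+m}$ continuously to $M_s$
\cite[Section~3 and Proposition~4.2]{CRW1}. Hence $H(t)$ is self-adjoint on $M_{2k}$,
with discrete spectrum and Schwartz eigenfunctions. If $\Lambda(t) = H(t) + C \geqs 1$
then
\begin{equation}\label{eq:normequiv}
\| \Lambda(t)^{s/2k} u \| \asymp \| u \|_s, \quad s \geqs 0.
\end{equation}

We use the following case of Kato's theorem \cite[Theorem~6.1]{Kato}.
Let $\mathcal Y \subseteq L^2$ be a densely embedded Hilbert space. Suppose that the
self-adjoint operators $H(t)$ are norm continuous as maps $\mathcal Y \to L^2$, and
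commute with a $C^1$ family of isomorphisms $\mathcal Y \to L^2$. Then they generate a
unique unitary propagator $\cK(t,\tau)$, and it is strongly continuous on $\mathcal Y$.
This applies to $\mathcal Y = M_{2kj}$ and $\Lambda(t)^j$ for each $j \geqs 1$.
The Floquet operator is $\cK = \cK(T,0)$.

\begin{lem}\label{lem:apriori}
Let $V$ be admissible and $s \geqs 0$. Then
$\| \cK(t,\tau) u_0 \|_s \lesssim e^{C_s |t-\tau|} \| u_0 \|_s$.
If $\partial_t V$ has degree at most $2k-2$ then
$\| \cK(t,\tau) u_0 \|_s \lesssim (1+|t-\tau|)^{s/2} \| u_0 \|_s$.
\end{lem}

\begin{proof}
By interpolation and density we may assume $s = 2kj$ and $u_0 \in \cS \setminus 0$.
The solution satisfies
\begin{equation*}
\Big| \frac{d}{dt} \| \Lambda^j u \| \Big| \leqs \| (\partial_t \Lambda^j) u \|.
\end{equation*}
The operator $\partial_t \Lambda^j$ has order $s$, so the first bound follows from
\eqref{eq:normequiv} and Gronwall's lemma. In the second case it has order $s-2$,
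and \eqref{eq:interpolation} gives
$| \frac{d}{dt} \| \Lambda^j u \|^{2/s} | \lesssim \| u_0 \|^{2/s}$.
\end{proof}

The angular momentum in a complex variable $w$ is $J_w = - i \partial / \partial \arg w$.
For $\omega > 0$ the operators $-\Delta_w + \omega^2 |w|^2$ and $J_w$ have the simple
joint spectrum
\begin{equation}\label{eq:planar}
\big( 2 \omega (n^+ + n^- + 1), \ n^+ - n^- \big), \quad n^\pm = 0,1,2,\dots.
\end{equation}
When $d$ is even we identify $\R^d$ with $\Cx^{d/2}$, and $L^2_m$ denotes the joint
eigenspace of the angular momenta with eigenvalues $m \in \Z^{d/2}$.
If $V(t,\cdot)$ depends only on the moduli of the complex coordinates, then
$\phi_m(t)$ denotes a unit eigenfunction for the lowest eigenvalue of $H(t)$ on $L^2_m$.

A \emph{charge space} in $L^2(\R^n)$ is a joint eigenspace of a finite, possibly empty,
family of commuting generators of rotations. An operator \emph{respects} it if it
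commutes with these generators.

\section{Adiabatic evolution at high energy}\label{sec:adiabatic}

At energy $R^{2k}$ the position has size $R$. The relevant small parameters are
\begin{equation}\label{eq:parameters}
h = R^{-k-1}, \qquad \ep = R^{1-k}, \qquad \delta = R^{-1/2}.
\end{equation}
Here $h$ is the effective Planck constant and $\ep$ is the time scale of the
oscillations. A further parameter $\eta \in (0,1]$, which may depend on $R$, measures a
spectral gap. We assume $\ep \leqs \delta \eta^2$.

Let $I = [t_0,t_1]$. We consider operators on $\R^n$, with variable $Y$, that depend
smoothly on $t \in I$. They depend also on $R$ and possibly on other parameters, and all
bounds are uniform in these unless we say otherwise.

\begin{enumerate}
\item[(A1)] $Q(t)$ and $N(t)$ are commuting Weyl quantizations of positive definite
quadratic forms in $(Y,\Xi) \in \R^{2n}$. The coefficients of $Q$ are bounded with all
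their derivatives. The form of $N$ is $\asymp |Y|^2 + |\Xi|^2$. No uniform lower bound is
required of $Q$.
\item[(A2)] $B(t)$ is a differential operator of order at most two. Each derivative in
$(t,Y)$ of its coefficients is bounded by $C \delta \eta (1+|Y|)^C$, with $C$ depending
on the derivative.
\item[(A3)] $Q$, $N$ and $B$ respect a fixed charge space $\cX$. The lowest eigenvalue
$\lambda_0(t)$ of $Q(t)$ on $\cX$ is simple, at distance $\gtrsim \eta$ from the others,
and $N(t) = Q(t)$ on its eigenspace.
\end{enumerate}

We write $f = \cO(\beta)$ if $\beta^{-1} (\eta \partial_t)^j f$ is bounded in $\cS(\R^n)$,
or in $\Cx$, for each $j \geqs 0$. For operators the notation means that these families
are equicontinuous on $\cX \cap \cS$. By Leibniz' rule the orders multiply under
composition.

\begin{lem}\label{lem:expansion}
Assume {\rm (A1)--(A3)}. There is a unit eigenfunction $v_0 = \cO(1)$ for $\lambda_0$,
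and for each integer $L \geqs 1$ there are $v = v_0 + \cO(\delta)$ in $\cX \cap \cS$ and a
complex function $\lambda = \lambda_0 + \cO(\delta \eta)$, such that
\begin{equation}\label{eq:quasi}
( - i \ep \partial_t + Q + B - \lambda) v = \cO(\delta^L).
\end{equation}
On a subinterval where $Q$ and $B$ are constant, $v_0$, $v$ and $\lambda$ are constant.
There $v$ lies in each charge space $\cX_* \subseteq \cX$ that contains $v_0$ and is
respected by $Q$ and $B$.
\end{lem}

\begin{proof}
We work in $\cX$. The norms $\| N(t)^j f \|$ define the topology of $\cS$, uniformly in all
parameters. A bounded function of $Q(t)$ commutes with $N(t)$, so its $L^2$ bound is
valid in each of these norms.

The eigenprojection $\Pi$ for $\lambda_0$ is the integral of the resolvent over a circle
of radius $c \eta$, which can be kept fixed locally in $t$. On this circle the resolvent
has norm $\lesssim \eta^{-1}$. Its $j$th derivative in $t$ is a sum of products of
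derivatives of $Q$ and at most $j+1$ resolvents. Thus $\Pi = \cO(1)$.

Choose $v_0$ by parallel transport, $\dot v_0 = \dot \Pi v_0$. Testing $Q$ on a fixed
function shows that $\lambda_0$ is bounded. Since $N v_0 = \lambda_0 v_0$, the function
$v_0$ is bounded in $\cS$, and differentiation of its equation gives $v_0 = \cO(1)$.
Hence $\dot \lambda_0 = (\dot Q v_0, v_0) = \cO(1)$.
The operator $\widetilde Q = Q - \lambda_0 + \eta \Pi$ has derivative $\cO(1)$, and its
inverse is a function of $Q$ of norm $\lesssim \eta^{-1}$. By repeated differentiation
of the inverse,
\begin{equation*}
G = \widetilde Q^{-1} (1 - \Pi) = \cO(\eta^{-1}), \qquad (Q - \lambda_0) G = 1 - \Pi.
\end{equation*}

Put $B' = B - i \ep \partial_t$. Since $\ep / \eta \leqs \delta \eta$, it maps
$\cO(\beta)$ to $\cO(\delta \eta \beta)$. For $j \geqs 1$ define
\begin{equation*}
\lambda_j = (B' v_{j-1}, v_0), \qquad
v_j = - G \Big( B' v_{j-1} - \sum_{l=1}^{j} \lambda_l v_{j-l} \Big).
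\end{equation*}
We have $v_j \perp v_0$ for $j \geqs 1$, so the argument of $G$ is orthogonal to $v_0$.
By induction $v_j = \cO(\delta^j)$ and $\lambda_j = \cO(\eta \delta^j)$.
With $v = v_0 + \dots + v_L$ and $\lambda = \lambda_0 + \dots + \lambda_L$, the left hand
side of \eqref{eq:quasi} equals
\begin{equation*}
B' v_L - \sum_{1 \leqs j,l \leqs L, \ j + l > L} \lambda_l v_j = \cO(\delta^L).
\end{equation*}
The last two claims follow from the recursion.
\end{proof}

Two more assumptions connect these operators with $H(t)$ for an admissible potential.

\begin{enumerate}
\item[(A4)] There are open sets $\Omega(t) \subseteq \R^n$ that contain a ball
$|Y| < c_0 h^{-1/2}$, isometries $\cT(t) : L^2(\Omega(t)) \to L^2(\R^d)$ and a smooth real
function $E(t)$, with the following property. If $v(t,Y)$ is smooth and supported in a
compact subset of the ball, then $\cT v \in C_c^\infty(I \times \R^d)$ and
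\begin{equation*}
\ep ( - i \partial_t + H) \cT v = \cT ( - i \ep \partial_t + Q + B + E) v.
\end{equation*}
\item[(A5)] Near each end point $t_*$ of $I$ the objects $V, \cT, Q, B, E$ are independent
of $t$, and $V$ depends only on the moduli of the complex coordinates.
There is a fixed charge space $\cX_* \subseteq \cX$, respected by $Q(t_*)$ and $B(t_*)$,
that contains $v_0(t_*)$. The second eigenvalue of $Q(t_*)$ on $\cX_*$ is at least
$\lambda_0(t_*) + 2g$ for a constant $g > 0$. The map $\cT(t_*)$ takes
$\cX_* \cap L^2(\Omega(t_*))$ onto a space $L^2_{m(t_*)}$, and the preimages of Schwartz
functions lie in $H_0^1(\Omega(t_*))$. On $\cX_*$ we have, in the sense of forms,
\begin{equation*}
Q = - \Delta + F^0, \qquad \cT^{-1} \ep H \cT = - \Delta + F + E.
\end{equation*}
Here $F^0$ is a quadratic polynomial with bounded coefficients,
$F \geqs c |Y|^2 - C$ with $c > 0$, and $F - F^0 \to 0$ locally uniformly as
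$R \to \infty$.
\end{enumerate}

\begin{lem}\label{lem:gap}
Assume {\rm (A5)}. For large $R$ the operator $\ep H(t_*) - E(t_*)$ on $L^2_{m(t_*)}$ has
at most one eigenvalue below $\lambda_0(t_*) + g$, counted with multiplicity.
\end{lem}

\begin{proof}
Otherwise, along a sequence $R \to \infty$, there are orthonormal $f_1, f_2 \in \cX_*$ on
whose span
\begin{equation*}
\int \big( |\nabla f|^2 + F |f|^2 \big) \, dY \leqs (\lambda_0 + g) \| f \|^2.
\end{equation*}
Extended by zero, they are bounded in $H^1(\R^n)$, and $|Y| f_j$ is bounded in $L^2$.
Along a subsequence they converge in $L^2$, almost everywhere, and weakly in $H^1$.
We may also assume that $\lambda_0 \to \lambda^\infty$ and that $F^0$ tends to a polynomial
$F^\infty \geqs c|Y|^2 - C$. By weak lower semicontinuity and Fatou's lemma,
$-\Delta + F^\infty \leqs \lambda^\infty + g$ on a two-dimensional subspace of $\cX_*$.
By the min-max principle, the second eigenvalue of $-\Delta + F^\infty$ on $\cX_*$ is the
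limit of that of $-\Delta + F^0$. It is therefore at least $\lambda^\infty + 2g$, which is
a contradiction.
\end{proof}

\begin{prop}\label{prop:adiabatic}
Assume {\rm (A1)--(A5)}. For large $R$ the lowest eigenvalue of $H(t_*)$ on
$L^2_{m(t_*)}$ is simple and equals $\ep^{-1} (E(t_*) + O(1))$, and
\begin{equation*}
\cK(t_1,t_0) \, \phi_{m(t_0)}(t_0) \simeq \phi_{m(t_1)}(t_1).
\end{equation*}
\end{prop}

\begin{proof}
Fix a large $L$ and take $v$ and $\lambda$ from Lemma \ref{lem:expansion}.
Let $\chi_0$ be a radial cutoff function supported in $|Y| < c_0$ and equal to one near
the origin. Put $\widetilde v = \chi_0(h^{1/2} Y) v$.
Then $\widetilde v - v = \cO(h^j)$ for all $j$, so $\widetilde v$ also satisfies
\eqref{eq:quasi}, and $\| \widetilde v \| \to 1$. By (A4) the unit vector
$u = \cT \widetilde v / \| \widetilde v \|$ satisfies
\begin{equation*}
\| ( - i \partial_t + H(t) - \omega(t) ) u \| \lesssim \ep^{-1} \delta^L
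\end{equation*}
for a complex function $\omega$. Since $\re (\partial_t u, u) = 0$, the inner product with
$u$ gives $|\operatorname{Im} \omega| \lesssim \ep^{-1} \delta^L$. We may therefore take
$\omega$ real. By Duhamel's formula
\begin{equation}\label{eq:duhamel}
\big\| \cK(t_1,t_0) u(t_0) - e^{-i \int_I \omega} u(t_1) \big\| \lesssim \ep^{-1} \delta^L.
\end{equation}

At an end point $\widetilde v \in \cX_*$ and $\partial_t \widetilde v = 0$.
Hence $u(t_*) \in L^2_{m(t_*)}$ and
\begin{equation*}
\| (\ep H - E - \lambda) u(t_*) \| \lesssim \delta^L, \qquad \lambda = \lambda_0 + o(1).
\end{equation*}
So $\ep H - E$ has an eigenvalue $\lambda_0 + o(1)$ on this space. By Lemma \ref{lem:gap} it
is the lowest one and it is simple, and the rest of the spectrum has distance at least
$g/2$ from $\lambda$. Thus $u(t_*)$ is within $O(\delta^L)$ of a unimodular multiple of
$\phi_{m(t_*)}(t_*)$. We insert this in \eqref{eq:duhamel} and recall that $L$ is arbitrary.
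\end{proof}

\section{Moving tori and a flow that commutes with scaling}\label{sec:tori}

In this section $\R^6 = \Cx^3$ and $I = [0,T/3]$. Let $\mathsf c z = (z_3,z_1,z_2)$ and
\begin{equation*}
S_\vt(z) = | z_1 z_3 \cos \vt - \bar z_1 z_2 \sin \vt |^2
+ \big( |z_2|^2 + |z_3|^2 - |z_1|^2 \big)^2.
\end{equation*}
Choose smooth nondecreasing functions $\vt$ and $\chi$ on $I$ as follows.
We let $\vt = 0$ near $t=0$ and $\vt = \pi/2$ on $[T/6,T/3]$. We let $\chi = 0$ on
$[0,T/6]$ and $\chi = 1$ near $t = T/3$. For $t \in I$ put
\begin{equation}\label{eq:potential1}
\begin{aligned}
S(t,z) & = (1-\chi(t)) S_{\vt(t)}(z) + \chi(t) S_0(\mathsf c z), \\
V(t,z) & = |z|^{2k} + K |z|^{2k-4} S(t,z),
\end{aligned}
\end{equation}
where $K > 0$. Since $V(T/3,z) = V(0,\mathsf c z)$, the rule
\begin{equation}\label{eq:cyclic}
V(t + T/3, z) = V(t, \mathsf c z)
\end{equation}
extends $V$ to an admissible potential. Near the end points of $I$ it depends only on
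$|z_1|, |z_2|, |z_3|$. For all $t \in I$ it is invariant under the torus action
\begin{equation}\label{eq:action}
z \mapsto ( e^{i \theta_1} z_1, e^{i \theta_2} z_2, e^{i(\theta_2 - 2\theta_1)} z_3),
\quad \theta \in \mathbf T^2.
\end{equation}

Let $q = (r_1,r_2,w) \in \cD = (0,\infty)^2 \times \Cx$ and, with $\vt = \vt(t)$,
\begin{equation*}
\Phi_t(\theta,q) = \big( e^{i\theta_1} r_1, \
e^{i\theta_2} (r_2 \cos \vt - w \sin \vt), \
e^{i(\theta_2 - 2\theta_1)} (r_2 \sin \vt + w \cos \vt) \big).
\end{equation*}
For fixed $z_1$ the pair $(z_2,z_3)$ is a unitary image of $e^{i\theta_2}(r_2,w)$.
Hence $\Phi_t$ is a diffeomorphism of $\mathbf T^2 \times \cD$ onto a set of full measure,
with Jacobian $r_1 r_2$, and $|\Phi_t(\theta,q)| = |q|$. In these coordinates
\begin{equation}\label{eq:Sreduced}
\begin{aligned}
S = {} & (1-\chi) \big( r_1^2 |w|^2 + (r_2^2 + |w|^2 - r_1^2)^2 \big) \\
& + \chi \big( r_2^2 |w|^2 + (r_1^2 + |w|^2 - r_2^2)^2 \big).
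\end{aligned}
\end{equation}
So $S$ vanishes exactly on the cone of tori $r_1 = r_2$, $w=0$.
The coordinates move with velocity $\dot \vt Z$, where
\begin{equation*}
Z(z) = \big( 0, \ - z_1 z_3 / \bar z_1, \ \bar z_1 z_2 / z_1 \big), \quad z_1 \neq 0.
\end{equation*}
This vector field is divergence free, invariant under \eqref{eq:action}, and homogeneous of
degree one. Thus its Hamiltonian $\langle \xi, Z \rangle$ satisfies \eqref{eq:critical}.

Let $\hat \mu \in \R^2$ be a unit vector. For $(q,\varpi) \in T^* \cD$ let $\xi$ be the
covector at $\Phi_t(\theta,q)$ whose pullback is $\hat \mu \, d\theta + \varpi \, dq$.
The function $p(t,q,\varpi) = |\xi|^2 + V$ does not depend on $\theta$.

\begin{lem}\label{lem:minimum}
If $K$ is large enough, depending only on $k$, then $p(t,\cdot)$ attains its infimum at a
single point $\rho_0 = (q_0,\varpi_0)$. This point is smooth in $(t,\hat \mu)$, the Hessian
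$p''(t,\rho_0)$ is positive definite, and uniformly in $(t,\hat\mu)$
\begin{equation}\label{eq:coercive}
p(t,\rho_0) \asymp 1, \qquad p(t,q,\varpi) - p(t,\rho_0) \gtrsim |q - q_0|^2.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathbb I(t,q)$ be the Gram matrix of the two generators of \eqref{eq:action}.
The minimum of $|\xi|^2$ over $\varpi$ is
$\Gamma(t,q) = \langle \mathbb I^{-1} \hat \mu, \hat \mu \rangle$, and $p - V - \Gamma$ is
a positive definite quadratic form in $\varpi - \varpi_*(t,q)$ for a smooth function
$\varpi_*$. It suffices to study $V + \Gamma$. The function $\Gamma$ is smooth on $\cD$ and
homogeneous of degree $-2$, and $\Gamma \gtrsim |q|^{-2}$.

Write $q = \varrho \omega$ with $|\omega| = 1$. Then
\begin{equation*}
V + \Gamma = \varrho^{2k} \big(1 + K S(t,\omega)\big) + \varrho^{-2} \Gamma(t,\omega)
\end{equation*}
has positive second derivative in $\varrho$. Its minimum over $\varrho$ is a constant times
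$( (1+KS) \Gamma^k )^{1/(k+1)}$. So we have to minimize
\begin{equation*}
f_K = S \Gamma^k + K^{-1} \Gamma^k
\end{equation*}
over the unit vectors in $\cD$. By \eqref{eq:Sreduced} the only zero of $S$ on the closure
of this set is $\omega_* = 2^{-1/2}(1,1,0)$, and the Hessian of $S$ on the sphere is
positive definite there. Hence $S \Gamma^k$ has positive definite Hessian on a small closed
coordinate ball around $\omega_*$, and it is at least some $c > 0$ off the interior of the
ball. These statements are uniform, since $(\vt,\chi,\hat\mu)$ ranges over a compact set.

For large $K$ the Hessian of $f_K$ is positive definite on the ball, $f_K(\omega_*) < c/2$,
and $f_K \geqs c$ off the interior. So $f_K$ has a unique minimum, which is nondegenerate,
and the same holds for $V + \Gamma$ and $p$. Smoothness follows from the implicit function
theorem. The argument also shows that outside any fixed neighborhood of $q_0$ the function
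$V + \Gamma$ exceeds its minimum by a fixed amount. Together with $V \geqs |q|^{2k}$ this
gives \eqref{eq:coercive}.
\end{proof}

We fix such a $K$. The matrix
\begin{equation*}
A = \begin{pmatrix} 0 & 1 \\ 1 & 2 \end{pmatrix}
\end{equation*}
has eigenvalues $1 \pm \sqrt 2$ and maps the set
$\Sigma = \{ \mu \in \Z^2 : 0 < \mu_1 \leqs \mu_2 \leqs 3 \mu_1 \}$ into itself.
For $\mu \in \Sigma$ put $\varphi_\mu = \phi_{(\mu_1,\mu_2,0)}(0)$.

\begin{prop}\label{prop:cat}
Let $V$ be given by \eqref{eq:potential1} and \eqref{eq:cyclic}. Let $\mu \in \Sigma$ and
$R = |\mu|^{1/(k+1)}$. Then $\| \varphi_\mu \|_s \asymp R^s$ for $s \geqs 0$, and
$\cK \varphi_\mu \simeq \varphi_{A^3 \mu}$.
\end{prop}

\begin{proof}
We verify (A1)--(A5) on $I$ with $n = 4$, $\eta = 1$ and $\hat \mu = h \mu$. The substitution
\begin{equation*}
u(t, R \Phi_t(\theta,q)) = (2\pi)^{-1} R^{-3} (r_1 r_2)^{-1/2}
e^{i \langle \mu, \theta \rangle} f(t,q)
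\end{equation*}
is an isometry from $L^2(\cD)$ into $L^2(\R^6)$. It turns $\ep(-i\partial_t + H)$ into
$- i \ep \partial_t + h^{-1} P$, where $P$ is the symmetric operator induced by
$- h^2 \Delta + V + i \ep h \dot \vt Z$. As a differential operator in $h D_q$ it has the
real Weyl symbol
\begin{equation*}
p + \ep a + h b, \qquad a = - \dot \vt \langle \xi, Z \rangle.
\end{equation*}
Here $p$, $a$ and $b$ are polynomials in $\varpi$ of degree at most two, with coefficients
that are smooth in $(t,q,\hat\mu,\ep,h)$ up to $\ep = h = 0$. It is the homogeneity
\eqref{eq:critical} that makes $a$ independent of $R$ for fixed $\hat \mu$.

Let $\mathcal J (q,\varpi) = (\varpi,-q)$ and define
\begin{equation*}
\rho = (\bar q, \bar \varpi)
= \rho_0 - \ep \, p''(\rho_0)^{-1} \big( \nabla a(\rho_0) + \mathcal J \dot \rho_0 \big).
\end{equation*}
Then, with all derivatives in $t$,
\begin{equation}\label{eq:center}
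\nabla (p + \ep a)(\rho) + \ep \mathcal J \dot \rho = O(\ep^2).
\end{equation}
We define $\cT v = u$ by the further substitution
\begin{equation*}
f(t,q) = h^{-1} e^{i \langle \bar \varpi, q - \bar q \rangle / h} v(t,Y),
\qquad q = \bar q + h^{1/2} Y.
\end{equation*}
With $X = (Y,\Xi)$, the operator $- i \ep \partial_t + h^{-1} P$ becomes $- i \ep \partial_t$
plus the Weyl operator with symbol
\begin{equation*}
h^{-1} (p + \ep a + h b)(\rho + h^{1/2} X)
+ \ep h^{-1/2} \langle \mathcal J \dot \rho, X \rangle
- \ep h^{-1} \langle \bar \varpi, \partial_t \bar q \rangle.
\end{equation*}
Let $E(t)$ be the value of this symbol at $X = 0$, and let $Q(t)$ have the symbol
$\frac12 \langle p''(\rho_0) X, X \rangle$. Let $B$ be the remainder, multiplied from the
left by a radial cutoff function of $h^{1/2} Y$ that equals one on the ball of radius $c_0$
and vanishes outside the ball of radius $2c_0$. Since $\bar q$ stays in a compact subset of
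$\cD$, this makes sense for small $c_0$, and (A4) holds. By Taylor's formula and
\eqref{eq:center}, the coefficients of $B$ satisfy the bounds in (A2) with the factor
\begin{equation*}
\ep^2 h^{-1/2} + \ep + h^{1/2} = R^{(5-3k)/2} + R^{1-k} + R^{-(k+1)/2} \leqs 3 \delta.
\end{equation*}

We take $N = Q$ and $\cX = L^2(\R^4)$. The Hessians $p''(\rho_0)$ range over a compact set of
positive definite matrices. By Williamson's normal form $Q$ is metaplectically equivalent to
a sum of harmonic oscillators with frequencies $\asymp 1$. This gives (A1) and (A3), and it
shows that $v_0$ is a Gaussian.

Near an end point of $I$ we have $a = 0$ and $\rho = \rho_0$, and $P$ is invariant under
rotations of $w$. Since the minimum of $p$ is unique, $w$ and its dual variable vanish at
$\rho_0$. The variables dual to $r_1$ and $r_2$ enter $p$ only through the sum of their
squares, so $\varpi_0 = 0$. Thus $Q$ and $B$ respect $\cX_* = \ker J_w$. The function $v_0$
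is an eigenfunction of $J_w$ that does not vanish at the origin, so $v_0 \in \cX_*$.
The formula for $\Phi_t$ shows that $\cX_*$ corresponds to $L^2_{m(t_*)}$, where
\begin{equation*}
m(0) = (\mu_1,\mu_2,0), \qquad m(T/3) = (\mu_1 + 2\mu_2, 0, \mu_2).
\end{equation*}
Let $m'$ and $m''$ be the two nonzero entries. Then $h m', h m'' \asymp 1$, and on $\cX_*$
\begin{equation*}
P = - h^2 \Delta_q + p(q,0) - \frac{h^2}{4 r_1^2} - \frac{h^2}{4 r_2^2},
\qquad p(q,0) = V + \frac{(h m')^2}{r_1^2} + \frac{(h m'')^2}{r_2^2}.
\end{equation*}
The potential here is at least $(1 - C h^2) p(q,0)$, and $E = h^{-1} p(\rho_0) + O(h)$.
So \eqref{eq:coercive} gives $F \geqs c|Y|^2 - C$, and $F - F^0 \to 0$ by Taylor's formula.
Schwartz functions in $L^2_{m(t_*)}$ vanish to orders $m'$ and $m''$ at $r_1 = 0$ and
$r_2 = 0$, so their preimages lie in $H_0^1$. This proves (A5).

By Proposition \ref{prop:adiabatic} the eigenvalue of $\varphi_\mu$ is $\asymp R^{2k}$, and
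\eqref{eq:normequiv} gives the first claim. Put $\mathcal C f = f \circ \mathsf c$.
By \eqref{eq:cyclic} we have $H(t + T/3) = \mathcal C H(t) \mathcal C^{-1}$. Hence
$\phi_{m(T/3)}(T/3)$ is a unimodular multiple of $\mathcal C \varphi_{A\mu}$, and
Proposition \ref{prop:adiabatic} says that
\begin{equation*}
\mathcal C^{-1} \cK(T/3,0) \varphi_\mu \simeq \varphi_{A \mu}.
\end{equation*}
Since $\mathcal C^3 = 1$ we have $\cK = (\mathcal C^{-1} \cK(T/3,0))^3$. The second claim
follows, because $|A \mu| \asymp |\mu|$.
\end{proof}

\section{Periodic forcing of lower degree}\label{sec:lower}

Now $k \geqs 8$, and the points of $\R^8$ are written $(z,y) \in \Cx^2 \times \Cx^2$. Let
\begin{equation}\label{eq:V0}
V_0 = |z|^{2k} + |y|^{2k}
+ k |z|^{2k-4} \big( (16 |z_1|^2 + 64 |z_2|^2) |y_1|^2 + 25 |z|^2 |y_2|^2 \big).
\end{equation}
In the subspace $y = 0$ the circular orbits $e^{i \theta} z$ of a given radius all have the
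same energy. A force of lower degree can therefore move the particle from one of them to
another. This changes the frequency of $y_1$ by a factor that does not depend on the energy.

Choose smooth $T$-periodic functions $\vt$ and $\beta$, with values in $[0,\pi/2]$ and
$[0,1]$, as follows. We let $\vt = 0$ near $t = 0$ and $\vt = \pi/2$ near $t = T/2$.
We let $\beta = 0$ near these two points, and $\beta = 1$ wherever $0 < \vt < \pi/2$.
Put $\kappa = 2$ on the first half of the period and $\kappa = 0$ on the second. With
\begin{equation*}
\zeta_1 = z_1 \cos \vt + z_2 \sin \vt, \qquad \zeta_2 = - z_1 \sin \vt + z_2 \cos \vt,
\end{equation*}
define
\begin{equation}\label{eq:W}
W = |z|^{2k-4} |\zeta_2|^2
+ \beta(t) |z|^{2k-4-\kappa} \re ( \zeta_1^\kappa \, \bar y_1 y_2 ).
\end{equation}
This is a homogeneous polynomial of degree $2k-2$. Its coefficients are smooth, since $\beta$
vanishes near the jumps of $\kappa$. So $V = V_0 + \alpha W$ is admissible.
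For $\ell \geqs 1$ put $\varphi_\ell = \phi_{(\ell,0,1,0)}(0)$.

\begin{prop}\label{prop:pump}
Let $\alpha > 0$, and define $R$ by $\sqrt k R^{k+1} = \ell + 2$. Then
$\| \varphi_\ell \|_s \asymp R^s$ for $s \geqs 0$, and
$\cK \varphi_\ell \simeq \varphi_{\ell+2}$.
\end{prop}

\begin{proof}
We verify (A1)--(A5) on each half period, with $n = 7$ and $\eta = R^{-2}$.
Note that $\ep \leqs R^{-7} \leqs \delta \eta^2$. On a half period $V$ is invariant under
$(z,y_1,y_2) \mapsto (e^{i\theta} z, e^{i \kappa \theta} y_1, y_2)$. We use the coordinates
\begin{equation*}
(\zeta_1,\zeta_2,y_1,y_2) = R \, ( e^{i\theta} r, e^{i\theta} w_0, e^{i\kappa\theta} w_1, w_2),
\quad q = (r,w_0,w_1,w_2) \in (0,\infty) \times \Cx^3,
\end{equation*}
and the isometry $u = R^{-4} (2 \pi r)^{-1/2} e^{i (\ell+2) \theta} f(t,q)$.
With $J = J_{w_0} + \kappa J_{w_1}$ we have $h J_{\zeta_1} = \sqrt k - h J$ on such functions.
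Hence $\ep(-i\partial_t + H)$ becomes $- i \ep \partial_t + h^{-1} P$, where
\begin{equation}\label{eq:P2}
P = - h^2 \Delta_q + \frac{(\sqrt k - h J)^2 - h^2/4}{r^2}
+ V_0 + \alpha \eta W + \ep \dot \vt \mathcal L.
\end{equation}
The potentials are here evaluated at $R = 1$. The operator $\mathcal L$ comes from the
rotation $z \mapsto \zeta$, whose Hamiltonian again satisfies \eqref{eq:critical}.
It is a symmetric first order operator in $h D_q$, with coefficients smooth in $(q,h)$.

The function $k r^{-2} + V_0$ has the unique minimum $k+1$, attained at $q_0 = (1,0,0,0)$.
The minimum is nondegenerate, and the function tends to infinity as $r \to 0$ and is
$\gtrsim |q|^{2k}$. Therefore
\begin{equation}\label{eq:coercive2}
k r^{-2} + V_0 - (k+1) \gtrsim |q - q_0|^2.
\end{equation}
Define $\cT$ by $f = h^{-7/4} v(t,Y)$ and $q = q_0 + h^{1/2} Y$, and write
$Y = (\varrho,w_0,w_1,w_2)$ for the new variables. The quadratic part of $h^{-1} P$,
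without its last term, is $Q = Q_1 + Q_2$, where
\begin{align*}
Q_1 & = - \partial_\varrho^2 + 2k(k+1) \varrho^2
- \Delta_{w_0} + (k + \alpha \eta) |w_0|^2 - 2 \sqrt k J_{w_0}, \\
Q_2 & = - \Delta_{w_1} - \Delta_{w_2} + k \nu^2 |w_1|^2 + 25 k |w_2|^2
- 2 \sqrt k \kappa J_{w_1} + \alpha \eta \beta \re (\bar w_1 w_2),
\end{align*}
and $\nu = (16 \cos^2 \vt + 64 \sin^2 \vt)^{1/2} \in [4,8]$.
We let $E$ be the constant term and cut off the remainder as in the proof of
Proposition \ref{prop:cat}. This gives (A4). It also gives (A2), with the factor
\begin{equation*}
h^{1/2} + \ep h^{-1/2} \leqs 2 R^{(3-k)/2} \leqs 2 R^{-5/2} = 2 \delta \eta.
\end{equation*}
Since $\kappa \leqs \nu/2$, assumption (A1) holds for large $R$ with
$N = Q + 2 \sqrt k J_{w_0}$.

Let $\cX$ be the space where $J_{w_1} + J_{w_2} = 1$. It is respected by $Q$, $N$ and $B$,
since $V$ is invariant under $y \mapsto e^{i\theta} y$. By \eqref{eq:planar} the ground
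state of $Q_1$ is simple and annihilated by $J_{w_0}$, and the gap above it is
$2 \sqrt{k + \alpha \eta} - 2 \sqrt k \asymp \eta$.

Next we consider $Q_2$ on $\cX$. For $\eta = 0$ its eigenvalues are, up to a common
additive term and the factor $2 \sqrt k$,
\begin{equation*}
(\nu - \kappa) n_1^+ + (\nu + \kappa) n_1^- + 5 n_2^+ + 5 n_2^-,
\qquad n_1^+ + n_2^+ - n_1^- - n_2^- = 1.
\end{equation*}
Two of these numbers are $\nu - \kappa$ and $5$. They differ by at most $3$, and all the
others exceed the smaller of them by at least $6$. The two eigenfunctions are $w_1 f_0$ and
$w_2 f_0$, where $f_0$ is a positive Gaussian. On their span the compression of
$\re(\bar w_1 w_2)$ has zero diagonal, and
\begin{equation*}
\big( \re(\bar w_1 w_2) w_1 f_0, w_2 f_0 \big) = \tfrac12 \| w_1 w_2 f_0 \|^2 > 0.
\end{equation*}
The pair is isolated, and the perturbation is relatively bounded and of size $O(\eta)$.
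By the Schur complement formula, the two lowest eigenvalues of $Q_2$ agree up to
$O(\eta^2)$ with those of its compression to this span. Their distance is therefore at least
\begin{equation*}
c \big( |\nu - \kappa - 5| + \eta \beta \big) - C \eta^2 \gtrsim \eta.
\end{equation*}
Indeed, either $\beta = 1$, or else $\nu \in \{4,8\}$ and $|\nu - \kappa - 5| \geqs 1$.
This proves (A3).

Near an end point we have $\beta = \dot \vt = 0$, and $Q$ and $B$ commute with each of
$J_{w_0}$, $J_{w_1}$ and $J_{w_2}$. If $\vt = 0$ then $\nu - \kappa < 5$, and their eigenvalues
on $v_0$ are $(0,1,0)$. If $\vt = \pi/2$ then $\nu - \kappa > 5$, and they are $(0,0,1)$.
Let $\cX_*$ be the corresponding joint eigenspace. By \eqref{eq:planar} the gap of $Q$ on
$\cX_*$ is bounded below. The space $\cX_*$ corresponds to $L^2_m$, where
\begin{equation*}
m = (\ell + 2 - \kappa, 0, 1, 0) \ \text{ if } \vt = 0,
\qquad m = (0, \ell+2, 0, 1) \ \text{ if } \vt = \pi/2.
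\end{equation*}
On $\cX_*$ the operator $J$ is a constant, and $W \geqs 0$. So \eqref{eq:P2} is
$- h^2 \Delta_q$ plus a potential that is at least $(1 - Ch)(k r^{-2} + V_0)$, and
$E = h^{-1}(k+1) + O(1)$. The rest of (A5) follows from \eqref{eq:coercive2} as before.

By Proposition \ref{prop:adiabatic} the eigenvalue of $\varphi_\ell$ is $\asymp R^{2k}$.
The two half periods, with $\kappa = 2$ and $\kappa = 0$, carry the lowest eigenfunctions
along
\begin{equation*}
(\ell,0,1,0) \longrightarrow (0,\ell+2,0,1) \longrightarrow (\ell+2,0,1,0)
\end{equation*}
in the sense of $\simeq$.
\end{proof}

\section{The Floquet spectrum and growth of Sobolev norms}\label{sec:main}

The next lemma turns an approximate shift into an exact one.

\begin{lem}\label{lem:shift}
Let $V$ be admissible. Let $(R_n)_{n \geqs 0}$ be increasing, with
$R_{n+1} \lesssim R_n$ and $R_n \gtrsim (1+n)^c$ for some $c > 0$. Suppose that for each
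$s \geqs 0$ the norm of $\cK^{-n}$ on $M_s$ is $\lesssim R_n^{C_s}$.
Let $(f_n)_{n \geqs 0}$ be orthonormal eigenfunctions of $H(0)$ such that
\begin{equation*}
\| f_n \|_s \asymp R_n^s, \qquad \| \cK f_n - f_{n+1} \| = O(R_n^{-L}),
\qquad s, L \geqs 0.
\end{equation*}
Then $\psi = \lim_{n \to \infty} \cK^{-n} f_n$ exists in $\cS$, and the following holds for
$s \geqs 0$ and $nT \leqs t \leqs (n+1)T$.
\begin{enumerate}
\item[(i)] The vectors $\cK^j \psi$, $j \in \Z$, are orthonormal.
\item[(ii)] $\| \cK(t,0) \psi \|_s \asymp R_n^s$.
\item[(iii)] If $u_0 \in M_s$ and $(u_0, \cK^j \psi) \neq 0$ for some $j \in \Z$, then
$\| \cK(t,0) u_0 \|_s \gtrsim R_n^s$, with a constant that depends on $u_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $d_n = f_{n+1} - \cK f_n$. We have $\| d_n \|_{2s} \lesssim R_n^{2s}$, so
\eqref{eq:interpolation} gives $\| d_n \|_s = O(R_n^{-L})$ for all $s$ and $L$.
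The differences of the sequence $\cK^{-n} f_n$ are $\cK^{-n-1} d_n$, and they are summable
in each $M_s$. Hence $\psi \in \cS$ exists, and
\begin{equation}\label{eq:asymptotic}
\| \cK^n \psi - f_n \|_s \leqs \sum_{l \geqs n} \| \cK^{n-l-1} d_l \|_s
\longrightarrow 0, \quad n \to \infty.
\end{equation}
Thus $(\cK^j \psi, \psi) = \lim_{n} (f_{n+j}, f_n)$, which proves (i).

By Lemma \ref{lem:apriori} it suffices to prove (ii) and (iii) for $t = nT$ with $n$ large.
Then (ii) follows from \eqref{eq:asymptotic}. For (iii) we note that
$(\cK^n u_0, f_{n+j}) \to (u_0, \cK^j \psi)$. Since $f_{n+j}$ is an eigenfunction of $H(0)$,
\eqref{eq:normequiv} gives
\begin{equation*}
\| \cK^n u_0 \|_s \gtrsim R_{n+j}^s \, | (\cK^n u_0, f_{n+j}) | \gtrsim R_n^s. \qedhere
\end{equation*}
\end{proof}

On the closed span of the vectors $\cK^j \psi$ the Floquet operator is the bilateral shift.
It is thus unitarily equivalent to multiplication by $e^{i\theta}$ on $L^2(\mathbf T)$, whose
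spectrum is absolutely continuous. We arrive at the main result.

\begin{thm}\label{thm:main1}
Let $d \geqs 6$, $k \geqs 2$ and $T > 0$, and let $\gamma$ be as in \eqref{eq:exprate}.
There are an admissible potential, homogeneous of degree $2k$, and a closed subspace
$\mathcal H \subseteq L^2(\R^d)$ that reduces $\cK$, with the following properties.
\begin{enumerate}
\item[(i)] The restriction of $\cK$ to $\mathcal H$ is a bilateral shift of infinite
multiplicity. In particular the absolutely continuous spectrum of $\cK$ is the whole unit
circle.
\item[(ii)] There is $u_0 \in \mathcal H \cap \cS$ such that the solution to
\eqref{eq:cauchy} satisfies \eqref{eq:exprate}.
\item[(iii)] If $s \geqs 0$ and $u_0 \in M_s$ is not orthogonal to $\mathcal H$, then
$\| u(t) \|_s \gtrsim e^{\gamma s t}$ for $t \geqs 0$. Such data form an open dense subset
of $M_s$.
\end{enumerate}
\end{thm}

\begin{proof}
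Let $d = 6$ and take the potential of Section \ref{sec:tori}. For an integer $l \geqs 1$ put
$\mu^{l,n} = A^{3n}(l,l) \in \Sigma$. For fixed $l$ we have
$|\mu^{l,n}| \asymp (1+\sqrt 2)^{3n}$, that is
\begin{equation*}
|\mu^{l,n}|^{\frac{1}{k+1}} \asymp R_n := e^{\gamma n T}.
\end{equation*}
The vectors $\mu^{l,n}$ are all distinct. Indeed their length increases with $n$, and $l$ is
the greatest common divisor of their entries since $\det A = -1$.
So the functions $f_{l,n} = \varphi_{\mu^{l,n}}$ are orthonormal.

By Proposition \ref{prop:cat} we can choose their phases successively so that
$\| \cK f_{l,n} - f_{l,n+1} \| = O(R_n^{-L})$ for all $L$. Lemma \ref{lem:apriori} gives the
required bound for $\cK^{-n}$. Thus Lemma \ref{lem:shift} yields $\psi_l \in \cS$.
By \eqref{eq:asymptotic},
\begin{equation*}
(\cK^j \psi_l, \psi_{l'}) = \lim_{n \to \infty} (f_{l,n+j}, f_{l',n}) = 0, \quad l \neq l'.
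\end{equation*}
Let $\mathcal H$ be the closed span of all $\cK^j \psi_l$. The claims follow from
Lemma \ref{lem:shift}, since $M_s \cap \mathcal H^\perp$ is a proper closed subspace of $M_s$.

If $d > 6$ we add $|x'|^{2k}$ to the potential, where $x' \in \R^{d-6}$, and multiply each
$f_{l,n}$ by the ground state of $-\Delta_{x'} + |x'|^{2k}$. The proof is otherwise the same.
\end{proof}

\begin{thm}\label{thm:main2}
Let $d \geqs 8$ and $k \geqs 8$. There are a positive definite homogeneous polynomial $V_0$ of
degree $2k$, and a real polynomial $W_1(t,x)$ of degree $2k-2$ in $x$ with smooth $1$-periodic
coefficients, with the following property. For every $\alpha > 0$ and $T > 0$ the Floquet
operator of
\begin{equation*}
H(t) = - \Delta + V_0(x) + \alpha W_1(t/T,x)
\end{equation*}
restricts to a bilateral shift on a reducing subspace $\mathcal H$, so its absolutely
continuous spectrum is the whole unit circle. Some solution with
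$u_0 \in \mathcal H \cap \cS$ satisfies \eqref{eq:powerrate}, and the lower bound in
\eqref{eq:powerrate} holds for each $u_0 \in M_s$ that is not orthogonal to $\mathcal H$.
\end{thm}

\begin{proof}
As above it suffices to treat $d = 8$. Take $V_0$ from \eqref{eq:V0}, and let $W_1$ be the
function \eqref{eq:W} for the period one. Then $W_1(t/T,x)$ has the form \eqref{eq:W} for the
period $T$. Put $R_n = (1+n)^{1/(k+1)}$ and $f_n = \varphi_{2n+1}$, with phases chosen by
Proposition \ref{prop:pump}. By the second part of Lemma \ref{lem:apriori}, the norm of
$\cK^{-n}$ on $M_s$ is bounded by a constant times a power of $R_n$.
So Lemma \ref{lem:shift} applies.
\end{proof}

\begin{rem}
Suppose that a $T$-periodic unitary change of variables reduces \eqref{eq:cauchy} to a time
independent Hamiltonian with pure point spectrum. Then $\cK$ has pure point spectrum.
The equation in Theorem \ref{thm:main2} is therefore not reducible in this sense for any
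period or any $\alpha > 0$.
\end{rem}

\section{Examples}\label{sec:examples}

\begin{example}
Let $k = 2$ and $d = 6$, so that $V = |z|^4 + K S(t,z)$ is quartic. Start from the lowest
eigenfunction with angular momenta $l(1,1,0)$, where $l$ is large. At the times $T/3$, $2T/3$
and $T$ the solution is close to eigenfunctions with angular momenta
\begin{equation*}
l(3,0,1), \qquad l(0,3,7), \qquad l(7,17,0).
\end{equation*}
The solution in Theorem \ref{thm:main1}~(ii) has energy
$(H(t)u(t),u(t)) \asymp (17 + 12 \sqrt 2)^{t/T}$.
\end{example}

\begin{example}
Let $k = d = 8$ in Theorem \ref{thm:main2}. Then $V_0$ has degree $16$, the forcing has degree
$14$, and there is a Schwartz solution whose energy is $\asymp t^{16/9}$ for large $t$.
\end{example}

\begin{rem}
The proofs use exact rotation symmetries that change during the period. This is why we need
several planes of rotation, and coefficients that are smooth but not analytic in time.
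We do not treat the dimensions $2 \leqs d \leqs 5$ or bounded forcing, and we do not determine
the spectrum of $\cK$ on $\mathcal H^\perp$.
\end{rem}

\end{document}
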